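# LENGTHS OF PERIODS AND CHOW STABILITY OF HYPERKÄHLER MANIFOLDS

Claude

*Autonomous unpublished manuscript*

## Introduction

We show in this note that, within a deformation class of hyperkähler manifolds and apart from finitely many families, the general polarized manifold is Chow stable in the embedding defined by the polarization itself. No power of the line bundle has to be taken. The proof locates in each family a member whose period lattice has no short vectors, and shows that on such a member a polarization of large degree behaves analytically like a high tensor power.

Let $L$ be a very ample line bundle on a smooth complex projective variety $X$, and put $N=h^0(X,L)$. The image of $X$ in $\mathbf P^{N-1}$ has a Chow form $\mathrm{Ch}(X)$, which is a vector in a representation of $SL_N$. One calls $(X,L)$ *Chow stable* if this vector has a closed orbit and a finite stabilizer. Below, the phrase always includes the assertion that $L$ is very ample.

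Deciding stability in a given embedding is a basic problem in the construction of moduli by invariant theory, and it has been solved in few cases. Mumford [Mum] proved that curves of genus $g\ge1$ and degree at least $2g+1$ are stable. Kempf [Ke] proved that abelian varieties are semistable. Morrison [Mor] proved the closely related Hilbert stability of K3 surfaces whose Picard group is generated by a class of degree at least $12$. The main general result is asymptotic: by Donaldson [Don] and Zhang [Zh], if $c_1(L)$ contains a Kähler metric of constant scalar curvature and $X$ has no holomorphic vector fields, then $(X,L^j)$ is Chow stable for $j\gg0$. The threshold depends on $(X,L)$, and the theorem says nothing about $j=1$. As far as we know, no counterpart of Morrison's theorem has been available for the higher-dimensional analogues of K3 surfaces.

By a *hyperkähler manifold* we mean a simply connected compact Kähler manifold $X$ for which $H^0(\Omega^2_X)$ is spanned by a symplectic form $\sigma$. The lattice $H^2(X,\mathbf Z)$ carries the Beauville–Bogomolov form $q$, which is integral of signature $(3,b_2-3)$. We fix a deformation class with $b_2\ge5$, a condition satisfied by all known examples. The pairs $(X,L)$ in this class with $L$ ample have a moduli space with infinitely many connected components. Each component is an irreducible quasi-projective variety, and there are finitely many for each value of $q(L)$ (cf. [Mar, §§7–8]).

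**Theorem.** *There is a constant $d_0$, depending only on the deformation class, such that in every component with $q(L)\ge d_0$ the general member $(X,L)$ is Chow stable.*

Here "general" refers to a non-empty Zariski open set, and $L$ may be primitive. Some exceptions are unavoidable, as K3 surfaces of degree two show. Generic very ampleness, which is part of the conclusion, has been studied with explicit bounds for the two infinite series of examples: see [Deb], [Pil], and for base point freeness [R], [Var].

Each of these moduli spaces therefore acquires a compactification from its own projective embedding.

**Corollary.** *Let $\mathcal M$ be a component with $q(L)\ge d_0$, and let $Z$ be the closure of the set of Chow points of its members embedded by $|L|$. Then $Z^{ss}/\!/SL_N$ is a projective variety birational to $\mathcal M$.*

The method also recognizes individual stable members. Let $P\subset H^2(X,\mathbf R)$ be the positive three-plane spanned by $\operatorname{Re}\sigma$, $\operatorname{Im}\sigma$ and $c_1(L)$. Write $\lambda_P$ for the orthogonal projection of a class $\lambda$ to $P$, so that $q(\lambda_P)$ is the squared length of the vector of normalized periods of $\lambda$. Set
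$$m(X,L)=\min\{\,q(\lambda_P)\mid 0\ne\lambda\in H^2(X,\mathbf Z),\ q(\lambda)\ge-B\,\},$$
where $B$ is the constant of the deformation class recalled in (H3) below.

**Proposition.** (i) *For every $\delta>0$ there is a number $d(\delta)$ such that every $(X,L)$ in the deformation class with $m(X,L)\ge\delta$ and $q(L)\ge d(\delta)$ is Chow stable.*

(ii) *Let $X$ be a simply connected projective manifold with $c_1(X)=0$, and let $C$ be a closed cone whose non-zero elements lie in the ample cone. Then $(X,L)$ is Chow stable for all but finitely many $L$ with $c_1(L)\in C$.*

Our arguments use compactness, so they give no value for $d_0$. They also do not decide whether *every* smooth member with very ample polarization of large degree is stable.

Several ingredients are borrowed. Proving a positivity statement for the general member of a moduli space by means of one member without short periods is the technique of Lazarsfeld [Laz] for abelian varieties, where such members come from Buser and Sarnak [BS]. Combining the monodromy action with deformations of Kähler classes is due to Verbitsky, and was applied to symplectic packings by Entov and Verbitsky [EV]. The analysis follows the plan of Donaldson [Don], with the eigenvalue estimate of Phong and Sturm [PS2]. What must be added is that the manifold varies and the line bundles are not powers of a fixed one. Bergman kernels for sequences of line bundles on a fixed manifold are studied in [CLMM].

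## §1. Polarizations of Large Degree

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that a Hermitian metric with local weight $e^{-\varphi}$ has curvature $dd^c\varphi$. For a proper holomorphic submersion, smooth convergence of forms on the fibres refers to a local differentiable trivialization. The analytic input is the following.

**Main Lemma.** *Let $X_k$ be the fibres of a proper holomorphic submersion over a sequence of points converging to a point with fibre $X_\infty$, where $H^0(X_\infty,T_{X_\infty})=0$. Let $\omega_k$ be Kähler forms of constant scalar curvature on $X_k$ converging smoothly to a Kähler form on $X_\infty$. Suppose that $L_k$ are line bundles on $X_k$ with*
$$c_1(L_k)=t_k[\omega_k],\qquad t_k\in\mathbf R,\quad t_k\to\infty .$$
*Then $(X_k,L_k)$ is Chow stable for all large $k$.*

The limit $X_\infty$ need not be projective. The proof occupies §2, and in this section we draw the consequences.

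Let $\Lambda$ be the lattice of our deformation class, and let $b\geq 5$ be its rank. Fix a connected component $\mathfrak M$ of the moduli space of marked manifolds, and let $\Gamma\subset O(\Lambda)$ be the subgroup preserving $\mathfrak M$. The *period* of a point of $\mathfrak M$ is the oriented positive plane $\Pi=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle\subset\Lambda_{\mathbf R}$. A Kähler class $\kappa$ completes $\Pi$ to an oriented positive three-plane. The resulting orientation of positive three-planes is the same throughout $\mathfrak M$, and we call it positive. We use three known facts.

**(H1)** The period map is a local isomorphism, and $\Gamma$ has finite index in $O(\Lambda)$ ([Ver]; see also [BL, Theorem 8.2]).

**(H2)** Two points of $\mathfrak M$ on which the same class $v\in\Lambda$ is ample define polarized manifolds in the same component of the moduli space. Two points of $\mathfrak M$ with the same period and a common Kähler class coincide ([Mar, §7 and Theorem 1.3]).

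**(H3)** There is a constant $B>0$ with the following property. Let $\Pi$ be an oriented positive plane and let $\kappa\in\Pi^\perp$ satisfy $q(\kappa)>0$, with $(\Pi,\kappa)$ positively oriented. Assume that no non-zero $\lambda\in\Lambda$ with $q(\lambda)\ge-B$ is orthogonal to both $\Pi$ and $\kappa$. Then $\kappa$ is a Kähler class on some point of $\mathfrak M$ with period $\Pi$. (This combines the description of the periods of hyperkähler metrics in [AV1] with the boundedness of the squares of primitive MBM classes in [AV2].)

A positive three-plane $P\subset\Lambda_{\mathbf R}$ defines a Euclidean norm
$$\|\lambda\|_P^2=2q(\lambda_P)-q(\lambda).$$
It satisfies $|q(\lambda)|\le\|\lambda\|_P^2$, and the covolume of $\Lambda$ for this norm does not depend on $P$.

**Lattice Lemma.** (a) *There is a $\delta_0>0$ such that every $v\in\Lambda$ with $q(v)>0$ lies in a positive three-plane $P$ with $\|\lambda\|_P\ge\delta_0$ for all non-zero $\lambda\in\Lambda$.*

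(b) *Let $P_k$ be positive three-planes for which the numbers $\|\lambda\|_{P_k}$, $0\ne\lambda\in\Lambda$, have a positive lower bound. Then along a subsequence there are $\gamma_k\in\Gamma$ such that $\gamma_kP_k$ converges to a positive three-plane.*

*Proof.* For (a) we use the non-divergence theorem of Dani and Margulis, in the following form [KM, Proposition 3.2 and Theorem 5.2]. There is a $\delta_0=\delta_0(b)>0$ with this property. Let $\Lambda$ be a lattice in a Euclidean space of dimension $b$, let $u_s$ be a one-parameter unipotent group, and let $I$ be a bounded interval. If
$$\sup_{s\in I}\operatorname{covol}(u_s\Delta)\ge1\tag{1}$$
for every non-zero primitive sublattice $\Delta\subset\Lambda$, then for some $s\in I$ the lattice $u_s\Lambda$ has no non-zero vector shorter than $\delta_0$.

Choose any positive three-plane $P_0\ni v$, and measure with $\|\cdot\|_{P_0}$. Only finitely many primitive sublattices $\Delta$ have covolume less than $1$. On each of them $q$ is degenerate, because $\det(q|_\Delta)$ is an integer of absolute value at most $\operatorname{covol}(\Delta)^2$.

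Let $H$ be the identity component of the stabilizer of $v$ in $O(\Lambda_{\mathbf R})$. Its Lie algebra $\mathfrak h\cong\mathfrak{so}(2,b-3)$ is semisimple without compact factors. The only proper non-zero $\mathfrak h$-invariant subspaces are $\mathbf Rv$ and $v^\perp$, and both are non-degenerate. So none of our finitely many subspaces $\Delta_{\mathbf R}$ is invariant.

Take a nilpotent element $\nu_0\in\mathfrak h$ lying in no proper ideal. Its $H$-conjugates span $\mathfrak h$. Hence, for each of our $\Delta$, the $h\in H$ for which $h\nu_0h^{-1}$ preserves $\Delta_{\mathbf R}$ form a proper analytic subset of $H$. Some conjugate $\nu$ therefore preserves none of them.

Put $u_s=e^{s\nu}$. For each of our $\Delta$ the polynomial $\operatorname{covol}(u_s\Delta)^2$ is non-constant, so (1) holds on $I=[0,T]$ for large $T$. With $s$ given by the theorem, $P=u_s^{-1}P_0$ is the required plane.

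For (b), Minkowski's reduction theory provides bases of $\Lambda$ that are bounded for $\|\cdot\|_{P_k}$. Their Gram matrices for $q$ are integral and bounded, hence constant along a subsequence. So there are $\gamma_k\in O(\Lambda)$ carrying these bases to one fixed basis. The norms $\|\cdot\|_{\gamma_kP_k}$ are then bounded and have constant determinant. They subconverge to a Euclidean norm, and the planes subconverge with them. Finally $\Gamma$ has finite index, so we may assume that the $\gamma_k$ lie in one coset $c\Gamma$ and replace them by $c^{-1}\gamma_k$. ∎

The Theorem and the Proposition both rest on the next observation.

**Claim.** *Let $v_k\in\Lambda$ satisfy $t_k=\sqrt{q(v_k)}\to\infty$, and let $\Pi_k\subset v_k^\perp$ be oriented positive planes. Suppose that $(\Pi_k,v_k/t_k)$ converges to a pair $(\Pi,\kappa)$ satisfying the hypotheses of* (H3). *Then for large $k$ there is a point of $\mathfrak M$ with period $\Pi_k$ on which $v_k$ is the class of an ample line bundle, and this polarized manifold is Chow stable.*

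*Proof.* Let $X_\infty$ be the manifold given by (H3). It has no holomorphic vector fields, since $T\cong\Omega^1$ and $h^{1,0}=0$. By (H1) its Kuranishi family has fibres $X_k$ with period $\Pi_k$, over points tending to the origin. The class $v_k$ is of type $(1,1)$ on $X_k$.

Let $\omega_\infty$ be the Ricci-flat Kähler form in the class $\kappa$. By Kodaira and Spencer [KS], there are Kähler forms $\alpha_k$ on $X_k$ converging smoothly to $\omega_\infty$. The real $(1,1)$-class $v_k/t_k-[\alpha_k]$ tends to zero, and so its $\alpha_k$-harmonic representative tends to zero smoothly. After adding this representative to $\alpha_k$, we may assume that $[\alpha_k]=v_k/t_k$.

Now apply the implicit function theorem to the Monge–Ampère equation, whose linearization at $\omega_\infty$ is the Laplacian. It gives Ricci-flat forms $\omega_k=\alpha_k+dd^cu_k$ with $u_k\to0$ smoothly. The Main Lemma applies to these forms. ∎

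*Proof of the Theorem.* Very ampleness and Chow stability are Zariski open conditions in families, and the components are irreducible. So it suffices to find one stable member in each component of large degree.

Suppose that there is a sequence of components with $q(L)\to\infty$ and without stable members. Mark one member of each so that it lies in $\mathfrak M$. Let $v_k\in\Lambda$ be the classes of the polarizations, and put $t_k=\sqrt{q(v_k)}$. By the two parts of the Lattice Lemma, after passing to a subsequence and changing the markings by elements of $\Gamma$, the vectors $v_k$ lie in a convergent sequence of positive three-planes. Hence we may assume that
$$v_k/t_k\longrightarrow\kappa,\qquad q(\kappa)=1.$$

Choose a positive plane $\Pi\subset\kappa^\perp$ that is not orthogonal to any non-zero vector of $\Lambda\cap\kappa^\perp$. This only excludes countably many proper analytic subsets. Orient $\Pi$ so that $(\Pi,\kappa)$ is positive, and let $\Pi_k$ be the orthogonal projection of $\Pi$ to $v_k^\perp$. The Claim produces, for large $k$, a Chow stable manifold in $\mathfrak M$ polarized by $v_k$. By (H2) it belongs to the $k$-th component, which is a contradiction. ∎

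*Proof of the Corollary.* The stable members form a dense open subset of $\mathcal M$. Their Chow points fill a dense subset of $Z$, and distinct members give distinct closed orbits. So the natural map from this open subset to $Z^{ss}/\!/SL_N$ is injective and dominant, hence birational. ∎

*Proof of the Proposition.* Suppose that (i) fails along a sequence $(X_k,L_k)$ with $q(L_k)\to\infty$. Mark these manifolds in $\mathfrak M$, and let $\Pi_k$, $v_k$ and $P_k$ be their periods, polarizations and three-planes.

If $0<\|\lambda\|^2_{P_k}<1$ for some $\lambda\in\Lambda$, then $q(\lambda)=0$, and so $\|\lambda\|^2_{P_k}\ge2\delta$. By part (b) of the Lattice Lemma we may therefore assume that $(\Pi_k,v_k/\sqrt{q(v_k)})$ converges to a pair $(\Pi,\kappa)$ spanning a positive three-plane $P$. For each non-zero $\lambda$ with $q(\lambda)\ge-B$, the inequality $q(\lambda_P)\ge\delta$ holds in the limit. Thus the Claim applies. By (H2) the stable manifold that it produces is $(X_k,L_k)$, a contradiction.

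For (ii), the manifold $X$ has no holomorphic vector fields, since they would be parallel for a Ricci-flat metric and $b_1(X)=0$. Any infinite set of integral classes in $C$ contains a sequence $v_k$ such that $v_k/t_k$ converges to a Kähler class, with $t_k\to\infty$. As in the proof of the Claim, the corresponding Ricci-flat forms converge smoothly. Apply the Main Lemma to the constant family. ∎

## §2. Proof of the Main Lemma

We shall construct an embedding of $X_k$ that is balanced up to an error $O(t_k^{-3})$. We then show that each one-parameter subgroup gains at least a constant times $t_k^{-2}$ in the Hilbert–Mumford weight.

Write $n=\dim X_k$ and $t=t_k$. Throughout, $k$ is large and all constants are independent of $k$. Since the metrics converge and $X_\infty$ has no holomorphic vector fields, Rellich's lemma gives
$$\int|h|^2\le C\int|\bar\partial h|^2,\qquad\int|w|^2\le C\int|\bar\partial w|^2\tag{2}$$
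on $(X_k,\omega_k)$, for all functions $h$ of mean zero and all $(1,0)$ vector fields $w$.

Call a collection of Kähler forms on the $X_k$ *bounded* if it is bounded in $C^\infty$ and uniformly positive. Let $\omega$ belong to such a collection, and let $L$ be a Hermitian line bundle with curvature $t\omega$. We use Hörmander's estimate in the following form [Dem, Chapter 5]. If $t$ is large and $dd^c\psi\ge-\frac t2\omega$, then for each $\bar\partial$-closed $L$-valued $(0,1)$-form $v$ there is a solution of $\bar\partial u=v$ with
$$\int|u|^2e^{-\psi}\le\frac Ct\int|v|^2e^{-\psi},\tag{3}$$
provided the right side is finite.

For a point $x$, put $\psi_x=n\beta\log|z-x|^2\le0$, where $z$ is a local coordinate and $\beta$ is a cut-off function of fixed size equal to $1$ near $x$. Then $dd^c\psi_x\ge-C\omega$, and $e^{-\psi_x}$ is not integrable at $x$. Nadel vanishing for the weights $\psi_x+\psi_y$, including the case $x=y$, shows that $L$ separates points and tangent vectors. In particular $L_k$ is very ample.

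Let $\rho=\sum|s_i|^2$ be the Bergman function of $L$, where $s_1,\dots,s_N$ is an orthonormal basis of sections for the volume form $\omega^n/n!$.

For the powers of a fixed line bundle on a fixed manifold, the theorem of Tian, Catlin, Zelditch and Lu gives an expansion $\rho\sim\sum a_j(\omega)t^{n-j}$. The $a_j$ are universal polynomials in the curvature and its covariant derivatives, and $a_j(c\,\omega)=c^{-j}a_j(\omega)$. One has $a_0=1$, and $a_1$ is a non-zero multiple of the scalar curvature. The expansion is uniform over bounded collections of metrics ([Don, Proposition 6], [MM, Theorem 4.1.1]). We extend it to our situation by gluing each coordinate ball into projective space.

**Basic Local Estimate.** *For every $Q$, uniformly for $\omega$ in a bounded collection and for all large real $t$ and all $L$ of curvature $t\omega$,*

(i) $\ \big\|\rho-\sum_{j=0}^Qa_j(\omega)t^{n-j}\big\|_{C^0}=O(t^{n-Q-1})$;

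(ii) $\ \|\rho\|_{C^8}=O(t^{2n+8})$.

*Proof.* The submersion provides a fixed finite number of coordinate balls $\{|z|<3\}$ on each $X_k$, such that the balls $\{|z|<\frac12\}$ cover. On $\{|z|\le2\}$ we can write $\omega=dd^c\varphi$ with $\varphi$ bounded in $C^\infty$. There $L$ has a holomorphic frame of squared norm $e^{-t\varphi}$. Let $f_i$ be the function representing $s_i$ in this frame.

On a ball of radius $1/t$ the weight $t\varphi$ varies by a bounded amount. Cauchy's inequalities, applied to an arbitrary section of norm one, therefore give
$$\sum_i|\partial^\alpha f_i|^2e^{-t\varphi}\le C_\alpha t^{2n+2|\alpha|}.$$
Differentiating $\rho=e^{-t\varphi}\sum|f_i|^2$ yields (ii).

For (i), put $m=\lfloor t\rfloor$. Choose a fixed positive integer $\ell$ and a fixed constant $b_0$ so that the function
$$\varphi_0=\ell\log(1+|z|^2)-b_0$$
is less than $\frac tm\varphi-1$ for $|z|\le1$, and greater than $\frac tm\varphi+1$ for $\frac32\le|z|\le2$. Take the regularized maximum of $\frac tm\varphi$ and $\varphi_0$ on $\{|z|<2\}$, and extend it by $\varphi_0$ outside. This defines a metric on $\mathcal O_{\mathbf P^n}(\ell)$. Its curvature $\tilde\omega$ ranges over a bounded collection of Kähler forms on $\mathbf P^n$.

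The bundle $\mathcal O(\ell m)$ has curvature $t\omega'$, where $\omega'=\frac mt\tilde\omega$. Over the unit ball, $(\mathcal O(\ell m),\omega')$ is isometric to $(L,\omega)$. By the classical expansion and the homogeneity of the $a_j$, the Bergman function of $(\mathcal O(\ell m),\omega')$ satisfies (i) on that ball.

It remains to compare the two Bergman functions at a point $x$ with $|x|\le\frac12$. Let $Y$ be one of the manifolds $X_k$ and $\mathbf P^n$, and let $Y'$ be the other. Let $f$ be a section of norm one on $Y$ orthogonal to all sections vanishing at $x$, so that $|f(x)|^2=\rho_Y(x)$. Fix an integer $J$ and balls $B_0\Subset B_1\Subset\dots\Subset B_J$ centred at $x$, of fixed radii at most $\frac14$. Take $\psi_x$ to be supported in $B_0$, and set
$$E_j=\int_{Y\setminus B_j}|f|^2 .$$

Choose a ball $B'$ with $B_j\Subset B'\Subset B_{j+1}$, and two smooth functions $\chi,\eta:Y\to[0,1]$. The function $\chi$ vanishes on $B'$ and equals $1$ outside $B_{j+1}$. The function $\eta$ equals $1$ on $B_j$ and is supported in $B'$. For a small fixed $c>0$, estimate (3) applies with
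$$\psi=\psi_x-ct\eta,\qquad v=f\,\bar\partial\chi .$$
This weight is non-positive, vanishes on the support of $v$, and is at most $-ct$ on $B_j$. The solution $u$ is holomorphic near $x$, and it satisfies
$$u(x)=0,\qquad\|u\|^2\le Ct^{-1}E_j,\qquad\int_{B_j}|u|^2\le Ce^{-ct}.$$
The holomorphic section $\chi f-u$ vanishes at $x$, so it is orthogonal to $f$. Therefore
$$E_{j+1}\le\int\chi|f|^2=|\langle u,f\rangle|\le Ce^{-ct/2}+Ct^{-1/2}E_j .$$
Since $E_0\le1$, it follows that $E_J=O(t^{-J/2})$.

Now let $\chi'$ be a cut-off function equal to $1$ on $B_J$ and supported in the unit ball, and regard $\chi'f$ as a smooth section on $Y'$. Correct it by (3) with the weight $\psi_x$. The result is a holomorphic section on $Y'$ with the same value as $f$ at $x$, and with norm at most $1+O(t^{-J/4})$. Hence
$$\rho_Y(x)\le\big(1+O(t^{-J/4})\big)\rho_{Y'}(x).$$
The roles of $Y$ and $Y'$ can be exchanged, and $J$ is arbitrary. This proves (i). ∎

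Next we perturb the metric so that $\rho$ becomes nearly constant. Put $Q=3n+13$ and
$$\omega=\omega_k+dd^c\sum_{j=1}^{Q-1}t^{-j}u_j ,$$
with functions $u_j$ to be determined. Expand $\sum_{j\le Q}a_j(\omega)t^{-j}$ in powers of $t^{-1}$. The coefficients of $t^0$ and $t^{-1}$ are constant, because $\omega_k$ has constant scalar curvature. For $1\le j<Q$, the coefficient of $t^{-j-1}$ has the form
$$c_n\,\mathcal D^*\mathcal D\,u_j+G_j(u_1,\dots,u_{j-1}).$$
Here $c_n\ne0$, the operator $\mathcal D=\bar\partial\nabla^{1,0}$ is formed with $\omega_k$, and $G_j$ is a differential expression with uniformly bounded coefficients.

By (2), the self-adjoint elliptic operator $\mathcal D^*\mathcal D$ is uniformly invertible on functions of mean zero. So we can choose the $u_j$ successively, bounded in $C^\infty$, in such a way that all these coefficients are constant. The resulting forms $\omega$ make up a bounded collection, and $L_k$ has a metric of curvature $t\omega$. The Basic Local Estimate gives
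$$\rho=c\,t^n(1+\epsilon),\qquad\|\epsilon\|_{C^0}=O(t^{-Q-1}),\qquad\|\epsilon\|_{C^8}=O(t^{n+8}),$$
where $c=1+O(t^{-1})$ is a constant. In particular $N=O(t^n)$. The interpolation inequality $\|\epsilon\|_{C^4}^2\le C\|\epsilon\|_{C^0}\|\epsilon\|_{C^8}$ then shows that
$$\|\epsilon\|_{C^4}=O(t^{-n-3}).$$

Embed $X=X_k$ in $\mathbf P^{N-1}$ by the orthonormal basis $s_i$. The Fubini–Study form restricts to
$$\theta=t\omega+dd^c\log(1+\epsilon).$$
Thus $\theta/t$ is uniformly positive and bounded in $C^2$. Consider the Hermitian matrix
$$M_{ij}=\int_X\frac{z_i\bar z_j}{|z|^2}\,\frac{\theta^n}{n!}=\int_X\langle s_i,s_j\rangle\,\frac{\theta^n}{\rho\,\omega^n}\,\frac{\omega^n}{n!}.$$
The function $\theta^n/(\rho\,\omega^n)$ equals $c^{-1}+O(t^{-n-3})$, and so
$$\|M-c^{-1}I\|_{\rm op}=O(t^{-n-3}).\tag{4}$$

We can now test stability. From here on, norms and integrals are taken with the Fubini–Study metric. Let $A$ be a traceless Hermitian matrix with $\|A\|_{\rm op}=1$. Put $h=\langle Az,z\rangle/|z|^2$, and let $\xi$ be the holomorphic vector field on $\mathbf P^{N-1}$ generated by $A$. Along a submanifold, write $\xi=\xi^T+\xi^\perp$ for its tangential and normal parts. With the usual normalization,
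$$|\xi|^2=\frac{|Az|^2}{|z|^2}-h^2,\qquad|\bar\partial(h|_X)|=|\xi^T|.$$

By [Zh] (see also [PS1]), there is a continuous, unitarily invariant norm on Chow forms for which the derivative of $\log\|e^{sA}\mathrm{Ch}(X)\|$ is a fixed positive multiple of
$$F(s)=\int_{e^{sA}X}h .$$
Differentiating once more gives the standard formula
$$F'(s)=2\int_{e^{sA}X}|\xi^\perp|^2\ \ge0 .$$

For $s\ge0$, the pull-back of the Fubini–Study metric by $e^{sA}$ is at least $e^{-8s}$ times that metric. Moreover $e^{sA}$ preserves $\xi$, and $|\xi^\perp|$ is the distance from $\xi$ to the tangent space. Hence $F'(s)\ge e^{-8(n+1)s}F'(0)$, and so
$$F(s)\ge F(0)+e^{-8(n+1)}F'(0)\qquad\text{for }s\ge1.\tag{5}$$
Since $\operatorname{tr}A=0$ and $N=O(t^n)$, estimate (4) gives
$$F(0)=\operatorname{tr}(AM)=O(t^{-3}).\tag{6}$$

It remains to bound $F'(0)$ from below. By (4),
$$\tfrac12\le\operatorname{tr}(A^2M)=\int_X|\xi^\perp|^2+\int_X|\xi^T|^2+\int_Xh^2 .$$
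Rescale the inequalities (2) to the metric $\theta$, and use (6) to control the mean of $h$. This yields
$$\int_Xh^2\le Ct\int_X|\xi^T|^2+o(1),\qquad\int_X|\xi^T|^2\le Ct\int_X|\bar\partial\xi^T|^2 .$$

Because $\xi$ is holomorphic, $\bar\partial\xi^T$ is obtained by applying the adjoint of the second fundamental form $\mathrm{II}$ to $\xi^\perp$. By the Gauss equation, $|\mathrm{II}|^2$ is a dimensional constant minus a multiple of the scalar curvature of $\theta$. That curvature is $O(t^{-1})$, so $|\bar\partial\xi^T|\le C|\xi^\perp|$. Combining these estimates,
$$\tfrac12\le Ct^2\int_X|\xi^\perp|^2+o(1).$$
Thus $F'(0)\ge c't^{-2}$, with $c'>0$ independent of $A$ and $k$.

By (5) and (6), once $k$ is large we have $F(s)\ge c''t^{-2}>0$ for all $s\ge1$ and all $A$. Every element of $SL_N$ is the product of a unitary matrix and some $e^{sA}$ with $s\geq 0$. Hence $\|g\cdot\mathrm{Ch}(X)\|\to\infty$ as $g\to\infty$ in $SL_N$. The orbit map is therefore proper, so the orbit is closed and the stabilizer is finite. ∎
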